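\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\St}{\mathrm{St}}

\numberwithin{equation}{section}

\begin{document}

\title[Symplectic structures and undecidability]{The existence of a symplectic structure is undecidable within a homeomorphism type of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Donaldson and Gompf showed that a closed 4-manifold is symplectic exactly when it carries a Lefschetz pencil. We prove that no algorithm decides whether this is the case, even for smooth structures on one fixed topological manifold. We construct a closed Lefschetz fibration $Z$, and for each Turing machine $T$ a smooth manifold $X_T$ homeomorphic to $Z$. If $T$ halts then $X_T$ is diffeomorphic to $Z$, and otherwise no finite cover of $X_T$ is symplectic. In both cases $X_T$ and $Z$ have the same Seiberg--Witten invariants in all finite covers. It follows that no computable family of invariants detects symplectic 4-manifolds.
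\end{abstract}

\maketitle

\section{Introduction}

Lefschetz fibrations give a finite description of symplectic 4-manifolds. A closed symplectic 4-manifold admits a Lefschetz pencil \cite{Don}, the total space of a pencil is symplectic \cite{GS}, and a pencil is encoded by a word in Dehn twists. Brown \cite{Brown} used this kind of description to associate maps of bordered Floer bimodules to Lefschetz fibrations with corners. Her construction takes the fibration as given. We are concerned here with the prior question, which is the existence problem of 4-dimensional symplectic topology: given a smooth 4-manifold, how can one tell whether it has such a structure?

The main obstruction is Taubes' theorem \cite{Taubes} that a symplectic manifold with $b^+>1$ has a nonzero Seiberg--Witten invariant. Kotschick, Morgan and Taubes \cite{KMT} showed that one obtains more by applying this theorem to finite covers. For products $S^1\times N^3$, Friedl and Vidussi \cite{FV} proved that the constraints coming from finite covers are sufficient. Since Floer homology also detects fibered 3-manifolds \cite{Ni}, it is natural to hope that some Floer-theoretic invariant detects Lefschetz fibrations, at least once the homeomorphism type is known. We show that no computable invariant can do so.

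All 4-manifolds below are smooth, connected and oriented, and homeomorphisms preserve orientation. Algorithms receive manifolds as PL triangulations, which in dimension four determine the smooth structure. With these conventions, our result is the following.

\begin{theorem}\label{main}
There is a closed symplectic 4-manifold $Z$, which is a Lefschetz fibration over $S^2$, and an algorithm which assigns to each Turing machine $T$ a closed 4-manifold $X_T$, such that:
\begin{enumerate}
\item $X_T$ is homeomorphic to $Z$.
\item There is a degree-preserving bijection between the finite covers of $X_T$ and those of $Z$, under which corresponding covers have the same Seiberg--Witten invariants.
\item If $T$ halts, then $X_T$ is diffeomorphic to $Z$.
\item If $T$ does not halt, then no finite cover of $X_T$, including $X_T$ itself, admits a symplectic form inducing either orientation.
\end{enumerate}
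Moreover, let $\mathcal{P}$ be any recursively enumerable set of triangulated 4-manifolds, none of which is diffeomorphic to $Z$. Then the algorithm may be chosen so that no $X_T$ lies in $\mathcal{P}$.
\end{theorem}

In Section 6 we deduce that the existence problem for symplectic structures on closed 4-manifolds is exactly as hard as the halting problem. We also show that it is undecidable whether a cobordism with corners is a cornered Lefschetz fibration in the sense of \cite{Brown}.

Undecidability in dimension four begins with Markov \cite{Markov}, who used surgery on circles to encode group presentations. His theorem was sharpened by Gordon \cite{Gordon} and Tancer \cite{Tancer}, among others, and $S^2\times S^2$ has recently been shown to be smoothly unrecognizable \cite{Two}. In these results it is the fundamental group of the input that cannot be determined. In Theorem \ref{main} the homeomorphism type is known in advance, and only the smooth structure varies.

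The construction exploits a difference between the smooth and topological categories. For a suitable group $G$, we choose $Z$ with fundamental group $G*\langle u\rangle$, so that $u$ is carried by a topological $S^1\times S^3$ summand. We add a smooth $S^1\times S^3$ summand, with generator $t$. Given $w\in G$, we then perform surgery on a circle representing
\[
u^{-1}\,w\,t\,w^{-1}\,t^{-2}.
\]
This circle runs once over the summand carrying $u$, so the result $X_w$ is always homeomorphic to $Z$. If $w=1$ it also runs once over the summand carrying $t$, and $X_w$ is diffeomorphic to $Z$. If $w$ survives in a finite quotient of $G$, then a finite cover of $X_w$ splits along a hypersurface of positive scalar curvature in a way that Taubes' theorem forbids.

This use of covers follows \cite{KMT}. Fintushel and Stern \cite{FS} also used covers to separate homeomorphic manifolds with equal Seiberg--Witten invariants. Our surgery is invisible to those invariants because of a formula of Ozsv\'ath and Szab\'o \cite{OS}; the same principle is applied to doubles of ribbon homology cobordisms in \cite{DLVW}.

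The last step is a diagonal argument. By the theorems of Donaldson and Gompf, symplectic 4-manifolds can be listed by an algorithm. This allows us to choose elements $w$ which die in every finite quotient, so that the obstruction above disappears, but for which $X_w$ is nevertheless not symplectic unless $T$ halts.

\section{Words and finite quotients}

In this section we construct the group $G$. We say that an element of a group \emph{survives} if it has nontrivial image in some finite quotient.

\begin{lemma}\label{group}
Let $A$ and $B$ be disjoint recursively enumerable subsets of $\mathbb{N}$. There is a finitely presented group $G$, with a computable sequence of words $w_n$, such that $w_n=1$ in $G$ for $n\in A$, and $w_n$ survives for $n\in B$.
\end{lemma}

Results of this type are due to Gurevich \cite{Gur} for semigroups, and to Slobodskoi \cite{Slo} and Kharlampovich \cite{Kha} for groups; see also \cite[Section 2]{BW}. Since we need this exact form, we include a proof.

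\subsection{Machines and rings}

Choose a deterministic Turing machine which, on input $n$, halts in a state $q_A$ if $n\in A$, halts in a state $q_B$ if $n\in B$, and otherwise runs forever. We write it in the usual way as a rewriting system on a finite alphabet, consisting of tape symbols, end markers and states. A \emph{configuration} is a word containing exactly one state. There are finitely many rules $l\to r$, whose sides are configurations. At most one rule applies to any configuration, and none applies if the state is $q_A$ or $q_B$. Let $c_n$ be the initial configuration for the input $n$.

Add a letter $z$, which will count steps. Let $S$ be the monoid generated by all of these letters, subject to the relations that $z$ is central and that $l=rz$ for each rule. Then
\[
R=\Z[S]/(q_A)
\]
is a finitely presented ring.

\begin{lemma}\label{ring}
If $n\in A$, then $c_n=0$ in $R$. If $n\in B$, then $c_n$ has nonzero image in a finite quotient of $R$.
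\end{lemma}

\begin{proof}
In either case the machine reaches a final configuration $h$ after some number $k$ of steps, and $c_n=hz^k$ in $S$. If $n\in A$, then $h$ contains $q_A$, and so $c_n=0$.

Suppose $n\in B$. Let $E$ be the set of words which, for some $0\le j\le k$, contain exactly $j$ copies of $z$, and which after deleting these become a configuration that rewrites to $h$ in exactly $k-j$ steps. The words in $E$ have bounded length, so $E$ is finite. It contains $c_n$, and none of its words contains $q_A$. Since the machine is deterministic and no rule applies to $h$, the set $E$ is preserved by applying any relation of $S$ in either direction.

Call $s\in S$ a divisor if $c_n\in SsS$. Every divisor is represented by a subword of a word in $E$. Hence there are finitely many divisors, and $q_A$ is not one of them. The elements which are not divisors span a two-sided ideal in $\mathbb{F}_2[S]$. The quotient by this ideal is a finite quotient of $R$, in which $c_n\neq0$.
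\end{proof}

\subsection{Steinberg groups}

The Steinberg group $\St_4(R)$ has generators $x_{ij}(a)$, for distinct $i,j\in\{1,2,3,4\}$ and $a\in R$. Its relations are
\begin{gather*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\\
[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k),\qquad
[x_{ij}(a),x_{kl}(b)]=1\quad(j\neq k,\ i\neq l).
\end{gather*}
Krsti\'c and McCool \cite{KMc} proved that this group is finitely presented whenever $R$ is a finitely presented ring.

\begin{proof}[Proof of Lemma \ref{group}]
Take $G=\St_4(R)$ and $w_n=x_{12}(c_n)$. Fix words in a finite generating set for the elements $x_{ij}(a)$ with $a$ a letter. The second relation then gives a recursive procedure for writing $w_n$ in the generators. If $c_n=0$, then $w_n=1$. If $c_n$ is nonzero in a finite quotient $R'$, then $w_n$ maps to a nontrivial elementary matrix in the finite group $GL_4(R')$.
\end{proof}

\section{Symplectic manifolds and Lefschetz pencils}

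\subsection{Listing symplectic manifolds}

We first record the algorithmic content of the correspondence between symplectic forms and pencils.

\begin{lemma}\label{list}
The set of triangulated closed 4-manifolds which admit a symplectic form is recursively enumerable. So is the set of those having a finite cover which admits a symplectic form inducing either orientation.
\end{lemma}

\begin{proof}
A closed 4-manifold is symplectic if and only if it admits a Lefschetz pencil in which each component of each fiber contains a base point \cite{Don}, \cite[Section 10.2]{GS}. Such pencils correspond to the following data: a compact oriented surface $\Sigma$ with nonempty boundary, and a factorization of its boundary multitwist into positive Dehn twists about homologically nontrivial curves. The word problem in mapping class groups is solvable, so these data can be listed.

For each factorization we can triangulate the total space. It is obtained from $\Sigma\times D^2$ by attaching 2-handles along the given curves, and then gluing on a disk bundle over the closed fiber. By applying all finite sequences of Pachner moves \cite{Pachner}, we list every triangulation of every symplectic 4-manifold. For the second statement, we run through the finite covers of the given manifold, with both orientations, and search for each of them in this list.
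\end{proof}

\subsection{A topological $S^1\times S^3$ summand}

We will use the following four results.

\begin{enumerate}
\item[(a)] Every finitely presented group is the fundamental group of a closed symplectic 4-manifold which contains a symplectic torus of square zero whose inclusion is trivial on $\pi_1$ \cite[Theorem 4.1]{Gompf}.

\item[(b)] The $K3$ surface $E(2)$ contains two disjoint nuclei, whose regular fibers $F_1$ and $F_2$ are symplectic for a common form \cite{GM,Gompf}. A nucleus is a neighborhood of a cusp fiber and a section of an elliptic fibration. Its boundary is a homology sphere, and its intersection form is that of $S^2\times S^2$. The complement of the fiber is simply connected, both in the nucleus and in $E(2)$.

\item[(c)] Let $N$ and $N'$ be compact simply connected smooth 4-manifolds, with the same homology sphere as boundary and with isomorphic even intersection forms. Then the identity of the boundary extends to a homeomorphism $N\to N'$ \cite{Freedman,Boyer}.

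\item[(d)] Consider two closed 4-manifolds with fundamental group $\pi$ and non-spin universal covers. If they have the same Euler characteristic, the same signature and the same fundamental class in $H_4(\pi;\Z)$, then they become diffeomorphic after connected sum with $m$ copies of $S^2\times S^2$, for all large $m$ \cite{Kreck}.
\end{enumerate}

\begin{lemma}\label{model}
Let $G$ be a finitely presented group. There is a closed symplectic 4-manifold $Z$ with $b^\pm(Z)>1$, a closed 4-manifold $M$ with $\pi_1(M)\cong G$, and a homeomorphism
\[
h\co Z\to M\cs(S^1\times S^3).
\]
The map $h$ is a diffeomorphism outside of a compact simply connected submanifold $N'\subset Z$ of codimension zero with connected boundary. We may take $Z$ to be a Lefschetz fibration over $S^2$, with a section and with nonseparating vanishing cycles.
\end{lemma}

\begin{proof}
Apply (a) to the group $G*\Z$, form the symplectic sum with $E(2)$ along the given torus and $F_1$, and blow up once away from the second nucleus $N$. Call the resulting manifold $Y$. By van Kampen's theorem $\pi_1(Y)=G*\Z$. The universal cover of $Y$ is not spin, and $F_2\subset N$ is a symplectic torus in $Y$.

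Let $M_0$ be obtained from $Y$ by surgery on a circle which generates the factor $\Z$ and misses the exceptional sphere. Then $\pi_1(M_0)=G$, and the trace of the surgery is a bordism from $Y$ to $M_0$ over $BG$. The projection $H_4(G*\Z)\to H_4(G)$ is an isomorphism, so (d) applies to $Y$ and $M_0\cs(S^1\times S^3)$. For some $m\geq1$ we obtain a diffeomorphism
\begin{equation}\label{stable}
Y\cs m(S^2\times S^2)\cong M_0\cs m(S^2\times S^2)\cs(S^1\times S^3).
\end{equation}

We now supply these copies of $S^2\times S^2$ topologically. Let $Z_0$ be the symplectic sum of $Y$ with the elliptic surface $E(2m)$, along $F_2$ and a fiber, using the framings given by the elliptic fibrations. This replaces $N$ by a simply connected manifold $N'$ with the same boundary. Since $N'$ embeds in $E(2m+2)$, its intersection form is even. The form is unimodular, of rank $24m+2$ and signature $-16m$. By (c), $N'$ is homeomorphic relative to its boundary to
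\[
N\cs m(S^2\times S^2)\cs mE(2).
\]
Combining this with \eqref{stable} gives the desired homeomorphism for $Z_0$, with
\[
M=M_0\cs m(S^2\times S^2)\cs mE(2).
\]

Finally, $Z_0$ has a Lefschetz pencil with irreducible fibers \cite{Don,Smith}. Let $Z$ be the blow-up at its base points. Up to diffeomorphism these points lie outside of $N'$, and we blow up $M$ the same number of times.
\end{proof}

\section{Surgery on a circle}

\subsection{Cancellation}

Surgery on a circle in a 4-manifold replaces a neighborhood $S^1\times D^3$ by $D^2\times S^2$. There are two framings, and all of our statements hold for either choice.

\begin{lemma}\label{cancel}
Let $U$ be a compact 4-manifold, and write $\pi_1(U\cs(S^1\times S^3))=\pi_1(U)*\langle s\rangle$. Let $\ell$ be a circle freely homotopic to $gs^{\pm1}$, for some $g\in\pi_1(U)$. Then the result of surgery on $\ell$ is diffeomorphic to $U$, relative to the boundary.
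\end{lemma}

\begin{proof}
Homotopic circles in a 4-manifold are isotopic, so we may assume that $\ell$ meets the sphere $\{pt\}\times S^3$ transversely in one point. A regular neighborhood of the union of $\ell$ and this sphere is a punctured $S^1\times S^3$, in which $\ell$ is $S^1\times\{pt\}$. Surgery with either framing turns this neighborhood into a ball. Its complement is obtained from $U$ by deleting two balls and a neighborhood of an arc joining them, and so it is $U$ minus a ball.
\end{proof}

\subsection{The manifolds $X_w$}

Fix $G$, and let $Z$, $M$ and $h$ be as in Lemma \ref{model}. We use $h$ to write $\pi_1(Z)=G*\langle u\rangle$. Set
\[
V=Z\cs(S^1\times S^3),\qquad \pi_1(V)=G*\langle u\rangle*\langle t\rangle,
\]
where the sum is formed away from $N'$.

\begin{definition}
For a word $w$ in the generators of $G$, let $\ell_w\subset V$ be a circle representing $u^{-1}wtw^{-1}t^{-2}$. The manifold $X_w$ is the result of surgery on $\ell_w$.
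\end{definition}

As in Markov's construction, $X_w$ can be computed from $w$. We fix a triangulation of $V$, with edge loops representing the generators. Given $w$, we subdivide and put the corresponding loop in general position, and delete an open regular neighborhood of it. We then search for a PL homeomorphism from the new boundary to $S^1\times S^2$, and use it to attach $D^2\times S^2$. For use in Section 6.3, we carry out both the connected sum and the surgery away from a fixed neighborhood of a regular fiber of $Z$.

\begin{lemma}\label{homeo}
For every $w$, the manifold $X_w$ is homeomorphic to $Z$. If $w=1$ in $G$, then $X_w$ is diffeomorphic to $Z$.
\end{lemma}

\begin{proof}
If $w=1$, then $\ell_w$ represents $u^{-1}t^{-1}$, and we apply Lemma \ref{cancel} with $U=Z$ and $s=t$.

In general, since $N'$ is simply connected and has connected boundary, we may isotope $\ell_w$ off of $N'$. The map $h$ extends to a homeomorphism
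\[
V\to M\cs(S^1\times S^3)\cs(S^1\times S^3)
\]
which is a diffeomorphism near $\ell_w$. Thus $X_w$ is homeomorphic to the result of surgery on the image of $\ell_w$. Now apply Lemma \ref{cancel} with $s=u$ and $g=wtw^{-1}t^{-2}$, taking $U$ to be the sum of $M$ with the summand carrying $t$. The result is $M\cs(S^1\times S^3)$, which is homeomorphic to $Z$.
\end{proof}

\subsection{Seiberg--Witten invariants}

For a closed 4-manifold $X$ with $b^+>1$ and a spin$^c$ structure $\mathfrak{s}$, the Seiberg--Witten invariant $\SW_{X,\mathfrak{s}}$ is a linear function on $\Z[U]\otimes\Lambda^*H_1(X)$. We say that two manifolds have \emph{the same Seiberg--Witten invariants} if these functions agree up to sign, under an isomorphism of $H_1$, an isomorphism of $H^2$ preserving the intersection form, and a compatible bijection of spin$^c$ structures.

\begin{lemma}\label{formula}
Let $V'$ be a closed 4-manifold with $b^+>1$. Let $\gamma_1,\dots,\gamma_d$ be disjoint circles in $V'$, and suppose that there are classes $\phi_i\in H^1(V';\Z)$ with $\phi_i(\gamma_j)=\delta_{ij}$. Then the Seiberg--Witten invariants of the manifold $X$ obtained by surgery on these circles depend only on $V'$ and on the classes $[\gamma_i]\in H_1(V')$.
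\end{lemma}

\begin{proof}
First let $d=1$. By puncturing a hypersurface dual to $\phi_1$, we see that the new 2-sphere in $X$ is null-homologous. The trace of the surgery is obtained from $V'$ by attaching a 2-handle along $\gamma_1$, and from $X$ by attaching a 3-handle along this sphere. Its second cohomology therefore restricts isomorphically to both ends. This identifies the groups $H^2$, the intersection forms, and the spin$^c$ structures of $X$ and $V'$. We also have $H_1(X)=H_1(V')/[\gamma_1]$.

In this situation, \cite[Proposition 2.2]{OS} states that $\SW_{X,\mathfrak{s}}(a)=\pm\SW_{V',\mathfrak{s}}(a\cdot[\gamma_1])$. For general $d$, the classes $\phi_i$ with $i>1$ descend to the result of the first surgery. By induction,
\[
\SW_{X,\mathfrak{s}}(a)=\pm\SW_{V',\mathfrak{s}}(a\cdot[\gamma_1]\cdots[\gamma_d]).\qedhere
\]
\end{proof}

\begin{lemma}\label{same}
If $w$ does not survive, then there is a degree-preserving bijection between the finite covers of $X_w$ and those of $Z$, under which corresponding covers have the same Seiberg--Witten invariants.
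\end{lemma}

\begin{proof}
Let $\ell_1$ be a circle representing $u^{-1}t^{-1}$ which meets the 3-sphere dual to $t$ exactly once. We identify $Z$ with the result of surgery on $\ell_1$. Let $K$ be the intersection of all subgroups of finite index in $\pi_1(V)$. This is a normal subgroup containing $w$, and so $\ell_w$ and $\ell_1$ agree modulo $K$.

The covers of $X_w$ of degree $d$ correspond to the covers $V'\to V$ of degree $d$ in which $\ell_w$ lifts to $d$ circles. Each is obtained from $V'$ by surgery on those circles. The same description holds for $Z$ and $\ell_1$. Since $\ell_w$ and $\ell_1$ agree modulo $K$, the same covers $V'$ occur in both cases.

Corresponding lifts of $\ell_w$ and $\ell_1$ differ by an element of $K$. The group $H_1(V')$ is residually finite, so $K$ maps to zero in it, and corresponding lifts are homologous. The $d$ lifts of the 3-sphere provide the classes $\phi_i$, and Lemma \ref{formula} applies.
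\end{proof}

\section{An obstruction and a diagonal argument}

\subsection{Finite covers}

Suppose that a closed 4-manifold is divided by a connected hypersurface of positive scalar curvature into two pieces, each with $b^+>0$. Then its Seiberg--Witten invariants vanish; see \cite[Sections 3.11 and 36.1]{KM}. By Taubes' theorem \cite{Taubes}, it has no symplectic form inducing its orientation. We will apply this when the hypersurface is a connected sum of copies of $S^1\times S^2$.

\begin{lemma}\label{quotient}
If $w$ survives, then $\pi_1(X_w)$ has a finite quotient in which the image of $\pi_1(Z)=G*\langle u\rangle$ is a proper subgroup.
\end{lemma}

\begin{proof}
Let $q\co G\to Q$ be a homomorphism to a finite group, such that $x=q(w)$ has order $k\geq2$. Let $L$ be the group ring of $Q$ over $\Z/(2^k-1)$, regarded as a left $Q$-module, and set
\[
a=\sum_{i=0}^{k-1}2^{-i}x^i\in L.
\]
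Then $a\neq0$. Since $2^{-k}x^k=1$, we have $xa=2a$.

Define $\rho\co\pi_1(V)\to L\rtimes Q$ by $\rho|_G=q$, $\rho(u)=1$ and $\rho(t)=a$. The word $u^{-1}wtw^{-1}t^{-2}$ maps to $xa-2a=0$ in $L$, and so $\rho$ descends to $\pi_1(X_w)$. The image of $G*\langle u\rangle$ lies in $Q$, while $\rho(t)$ does not.
\end{proof}

\begin{lemma}\label{obstruction}
If $w$ survives, then no finite cover of $X_w$ admits a symplectic form inducing either orientation.
\end{lemma}

\begin{proof}
Make $\ell_w$ transverse to the connected sum sphere in $V$. It then meets the punctured copy of $Z$ in a collection of arcs. Let $P$ be the complement of a neighborhood of these arcs in the punctured copy of $Z$. Thus $P$ is a connected submanifold of $X_w$, and it is the complement in $Z$ of a 4-dimensional 1-handlebody. In particular, $\partial P$ is a connected sum of copies of $S^1\times S^2$. Surfaces in $Z$ can be pushed off of a 1-handlebody, so $P$ contains closed surfaces of positive square and of negative square.

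Suppose that some finite cover of $X_w$ is symplectic. Symplectic forms pull back to further covers. We may therefore assume that this cover $X'$ is regular, and that its deck group surjects onto the quotient of Lemma \ref{quotient}. The map $\pi_1(P)\to\pi_1(X_w)$ factors through $\pi_1(Z)$, so the image of $\pi_1(P)$ in the deck group is a proper subgroup. Hence the preimage of $P$ has at least two components, $P_1$ and $P_2$. By taking preimages of surfaces, we see that each contains closed surfaces of both signs.

Every component of $\partial P_1$ is a finite cover of $\partial P$, and so is again a connected sum of copies of $S^1\times S^2$. Join these components in the pattern of a tree by disjoint arcs in $P_1$ which miss the surfaces, and delete neighborhoods of the arcs. We obtain a submanifold $P_1'$ whose boundary is a single connected sum of copies of $S^1\times S^2$. Its complement contains $P_2$. For either orientation of $X'$, both sides of $\partial P_1'$ have $b^+>0$, which is a contradiction.
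\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix a standard numbering of the programs with no input. Let $A$ be the set of $n$ such that program $n$ halts with output $0$, and let $B$ be the set of $n$ such that it halts with output $1$. Take $G$ and $w_n$ from Lemma \ref{group}, and take $Z$ from Lemma \ref{model}. These choices do not depend on $\mathcal{P}$. If no set $\mathcal{P}$ is specified, we take it to be empty. Define
\begin{align*}
C&=\{n: \text{some finite cover of }X_{w_n}\text{ is symplectic for some orientation}\},\\
D&=\{n: w_n\text{ survives, or }X_{w_n}\in\mathcal{P}\}.
\end{align*}
The set $C$ is recursively enumerable by Lemma \ref{list}. So is $D$, since we may list the homomorphisms from $G$ to finite groups. If $n\in A$, then $w_n=1$ and $X_{w_n}$ is diffeomorphic to $Z$. If $n\in B$, then Lemma \ref{obstruction} applies. Thus
\begin{equation}\label{disjoint}
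A\cap D=\emptyset,\qquad B\cap C=\emptyset.
\end{equation}

We now use a standard device from the theory of effectively inseparable sets. By Kleene's recursion theorem with parameters \cite[Chapter 11]{Rogers}, we can compute from $T$ a number $n$ such that program $n$ behaves as follows. It runs three searches in parallel, and stops as soon as one of them succeeds.
\begin{enumerate}
\item[(i)] It simulates $T$. If $T$ halts, it outputs $0$.
\item[(ii)] It enumerates $D$. If it finds $n$, it outputs $0$.
\item[(iii)] It enumerates $C$. If it finds $n$, it outputs $1$.
\end{enumerate}
Set $X_T=X_{w_n}$.

If the program were stopped by (ii), we would have $n\in A\cap D$. If it were stopped by (iii), we would have $n\in B\cap C$. By \eqref{disjoint}, it can only be stopped by (i).

Suppose that $T$ halts. Then the program stops with output $0$, so $n\in A$. Hence $X_T$ is diffeomorphic to $Z$, and $n\notin D$. Suppose instead that $T$ does not halt. Then the program never stops, so none of the searches ever succeeds, and $n$ lies in neither $C$ nor $D$. This proves (3) and (4).

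In both cases $n\notin D$. Therefore $X_T\notin\mathcal{P}$, and (2) follows from Lemma \ref{same}. Statement (1) is Lemma \ref{homeo}. \qed

\section{Applications}

\subsection{The complexity of the existence problem}

Lemma \ref{list} reduces the existence problem to the halting problem, and Theorem \ref{main} gives a reduction in the other direction.

\begin{corollary}
The problem of deciding whether a closed 4-manifold admits a symplectic form, or equivalently a Lefschetz pencil, is many-one equivalent to the halting problem. It remains undecidable when the input is known to be homeomorphic to $Z$ and to have the same Seiberg--Witten invariants as $Z$ in all finite covers.
\end{corollary}

A Lefschetz fibration with fibers of genus at least two has a symplectic total space \cite[Theorem 10.2.18]{GS}. The fibers of $Z$ have genus at least two, because $\pi_1(Z)$ is not abelian. So the existence of such a fibration is undecidable for the same inputs.

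\subsection{Computable invariants}

Call a sequence $I_1,I_2,\dots$ of diffeomorphism invariants \emph{computable} if its values are encoded by integers, and one algorithm calculates $I_j(X)$ from $j$ and a triangulation of $X$. Heegaard Floer theory is a source of such invariants, since the mod 2 Ozsv\'ath--Szab\'o invariants of a closed 4-manifold can be calculated combinatorially \cite{MOT}.

\begin{corollary}\label{invariants}
For any computable sequence of invariants, there is a non-symplectic manifold $X$, homeomorphic to $Z$, with $I_j(X)=I_j(Z)$ for all $j$.
\end{corollary}

\begin{proof}
Let $\mathcal{P}$ be the set of $X$ such that $I_j(X)\neq I_j(Z)$ for some $j$. Take $X=X_T$, for any machine $T$ which does not halt.
\end{proof}

\subsection{Cobordisms with corners}

Let $W$ be the complement in $Z$ of the neighborhood of a regular fiber that we fixed in Section 4.2. We identify its base with a rectangle, frame its section, and parametrize the fibers over the left and right edges. This makes $W$ a cornered Lefschetz fibration in the sense of \cite{Brown}, between two mapping cylinders $f$ and $f'$.

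\begin{corollary}
No algorithm decides whether a given cobordism with corners from $f$ to $f'$ can be given the structure of a cornered Lefschetz fibration, extending the structure on its boundary.
\end{corollary}

\begin{proof}
Removing the same neighborhood from $X_T$ gives a cobordism $W_T$ with the same boundary as $W$. It is obtained from $W\cs(S^1\times S^3)$ by surgery on $\ell_{w_n}$. The section shows that the meridian of the fiber is null-homotopic in $W$, so $\pi_1(W)=\pi_1(Z)$. If $T$ halts then $w_n=1$, and Lemma \ref{cancel} shows that $W_T$ is diffeomorphic to $W$ relative to the boundary.

Conversely, a cornered Lefschetz fibration on $W_T$ extends to a Lefschetz fibration on $X_T$, with fibers of genus at least two. Then $X_T$ is symplectic, and so $T$ halts.
\end{proof}

\section{Further remarks}

Brown \cite{Brown} proposes to extend her maps to all 4-manifolds by means of broken fibrations. Corollary \ref{invariants} limits what any such theory can see: if its invariants can be calculated, then they do not determine whether a broken fibration may be replaced by an honest one.

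When $T$ does not halt, we have shown that $X_T$ is not symplectic without exhibiting a geometric obstruction. The argument of Lemma \ref{obstruction} suggests that one should be found in an infinite cover, and that $X_w$ is symplectic only when $w=1$. We have not proved this.

Although the fundamental group of $X_T$ does not depend on $T$, it has unsolvable word problem, and our method requires this. We do not know whether the existence of a symplectic structure is decidable for simply connected 4-manifolds.

\end{document}
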